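\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Oc{\mathcal{O}}
\def\Uc{\mathcal{U}}
\def\Fc{\mathcal{F}}
\def\Lc{\mathcal{L}}
\def\Hb{\mathbf{H}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\newcommand{\qed}{\hfill~~\mbox{$\square$}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\Large\bf Bispectral Algebras of Partial Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A commutative algebra $A$ of differential operators in variables $z=(z_1,\dots,z_n)$ is bispectral if it has a family of common eigenfunctions,
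\begin{equation}\label{first}
Lu(z,\mu)=\lambda_L(\mu)\,u(z,\mu),\qquad L\in A,
\end{equation}
whose dependence on $\mu=(\mu_1,\dots,\mu_n)$ is governed by a second commutative algebra $B$ of differential operators:
\begin{equation}\label{second}
\Lambda u(z,\mu)=\theta_\Lambda(z)\,u(z,\mu),\qquad \Lambda\in B.
\end{equation}
The bispectral problem is to find all such algebras. For $n=1$, J.~Duistermaat and A.~Gr\"unbaum \cite{DG} solved it for algebras containing a Schr\"odinger operator. Apart from the Airy operator, they found only Bessel operators and their rational Darboux transforms. G.~Wilson \cite{W} solved it in rank one, where the answer consists of the rational Darboux transforms of operators with constant coefficients. Examples of every rank were obtained in \cite{BHY}, \cite{KR} from Bessel and Airy operators of higher order. E.~Horozov and T.~Milanov \cite{HM} proved that the bispectral operators which are Fuchsian at infinity all come from Bessel operators.

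For $n>1$ there is a large supply of examples. O.~Chalykh, M.~Feigin and A.~Veselov \cite{CV}, \cite{CFV} constructed bispectral algebras from Calogero--Moser operators with integer multiplicities and, more generally, from locus configurations of hyperplanes. Yu.~Berest and A.~Kasman \cite{BK} produced examples by Darboux transformations. Berest and Chalykh \cite{BC} introduced generalized locus configurations and intertwined their Schr\"odinger operators with Calogero--Moser operators of arbitrary multiplicities. G.~Felder, Y.~Markov, V.~Tarasov and A.~Varchenko \cite{FMTV}, who point out that the problem is open in higher dimension, found vector-valued examples, in which \eqref{first} are the Knizhnik--Zamolodchikov (KZ) equations and \eqref{second} are their dynamical differential equations. To our knowledge, no converse to these constructions has been proved for $n>1$.

In this paper we solve the bispectral problem, in every dimension and every rank, for elliptic algebras of scalar operators whose coefficients tend to constants at infinity. The answer is the following.

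\medskip
\noindent{\it Such an algebra is bispectral if and only if it is a rational Darboux transform of the Calogero--Moser system of a finite complex reflection group.}
\medskip

\noindent
No symmetry is assumed, and no condition is put on the singularities. The group and the multiplicities are recovered from the algebra. The function $u$ can be taken to be a linear combination, with rational coefficients, of the components of a solution of the KZ and dynamical equations of this group. In this sense equations of the type introduced in \cite{FMTV} underlie all scalar solutions in our class. Simple examples show that neither ellipticity nor the condition at infinity can be dropped.

In rank one the condition at infinity is automatic, and we obtain an $n$-dimensional form of Wilson's theorem: an elliptic algebra of rank one is bispectral if and only if its coefficients are rational. For Schr\"odinger operators we obtain an $n$-dimensional counterpart of the Duistermaat--Gr\"unbaum theorem: only the potentials of generalized locus configurations occur. The same conclusion follows for homogeneous Schr\"odinger operators with an elliptic algebra of integrals, with no assumption of bispectrality. Our classification is up to Darboux transformations. We do not give an explicit list of these, which would include a list of locus configurations.

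Several ideas are borrowed. The ad-condition is from \cite{DG}. That Darboux transformations preserve bispectrality is the principle of \cite{BHY}, \cite{KR}, \cite{BK}. That poles lie on hyperplanes was shown for Schr\"odinger operators by Berest and Veselov \cite{BV}. The construction of an intertwiner by lowering the degree of an operator follows \cite{CFV}, \cite{BC}. The new steps are the construction of the group and the proofs that the ad-condition forces Fuchsian singularities and a Hecke relation for the local monodromy.

The results are stated in Sect.~\ref{results}. In Sect.~\ref{KZ} we write down the KZ and dynamical equations of a reflection group and show that Darboux transforms of Calogero--Moser systems are bispectral. The group of a bispectral algebra is constructed in Sect.~\ref{group}, the singularities are studied in Sect.~\ref{sing}, and the Hecke relation is derived in Sect.~\ref{hecke}. In Sect.~\ref{main} we construct the intertwiner and finish the proofs.

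\section{Bispectral algebras and Calogero--Moser operators}\label{results}

\subsection{Elliptic algebras}
Let $V=\C^n$. Our operators have holomorphic coefficients in a ball in $V$, which we shrink when convenient. Symbols are functions of $(z,p)\in V\times V^*$. For an operator $P$ we denote by $P^{(j)}(z,p)$ the part of its full symbol of degree $\ord P-j$ in $p$.

A commutative algebra $A\ni1$ of differential operators is called {\it elliptic} if
\begin{itemize}
\item[(E1)] for every $L\in A$, the symbols $L^{(0)}$ and $L^{(1)}$ do not depend on $z$;
\item[(E2)] the principal symbols of the operators of positive order in $A$ have no common zero in $V^*\setminus\{0\}$.
\end{itemize}
For $n=1$, any commutative algebra containing an operator of positive order is brought to this form by a change of variable and conjugation by a function. Let $\gr A\subset\C[V^*]$ be the algebra of principal symbols. The {\it rank} of $A$ is the degree of $\C(V^*)$ over the fraction field of $\gr A$. For $n=1$ this is the greatest common divisor of the orders.

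We call $A$ {\it bispectral} if \eqref{first}, \eqref{second} hold for a holomorphic function $u\not\equiv0$ on a product of two balls in $\C^n$, and each of the families $\{\lambda_L\}$, $\{\theta_\Lambda\}$ contains $n$ functionally independent functions. Nothing is assumed about the form of the operators $\Lambda$.

Let $\Theta$ be the algebra of functions $\theta(z)$ such that, for each $L\in A$, we have $(\ad L)^N\theta=0$ for large $N$. We say that $A$ satisfies the {\it ad-condition} if $\Theta$ contains $n$ functionally independent functions. All these properties are preserved by translations of $z$ and by conjugation by $e^{\la\mu_0,z\ra}$, $\mu_0\in V^*$. A combination of these two operations will be called a {\it shift}.

Let $W\subset GL(V)$ be a finite complex reflection group, possibly trivial. For an affine hyperplane $H$ let $W_H$ be its pointwise stabilizer, a cyclic group of order $l_H$. If $l_H>1$, then $H$ is a {\it mirror}. Choose affine coordinates $(x,y)=(x,y_1,\dots,y_{n-1})$, centered at a generic point of $H$, such that $H=\{x=0\}$ and the $y_j$ are $W_H$-invariant. Suppose that the operators of $A$ are $W$-invariant and have rational coefficients. We say that $A$ is {\it Fuchsian} along $H$ if $L^{(j)}$ has a pole of order at most $j$ along $H$, for all $L\in A$ and all $j$. The {\it local monodromy} is defined by analytic continuation,
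$$(T_Hu)(x,y)=u(e^{2\pi i/l_H}x,y).$$
We say that $A$ satisfies the {\it Hecke relation} along $H$ if there is a polynomial $b_H$ of degree $l_H$ such that $b_H(T_H)u=0$ for all common eigenfunctions $u$ of $A$. If $H$ is not a mirror, this says that $T_H$ is a scalar.

\begin{theorem}\label{structure}
Let $A$ be an elliptic algebra which is bispectral, or which satisfies the ad-condition. Then its coefficients are rational functions with poles on finitely many hyperplanes. After a shift, there is a finite complex reflection group $W\subset GL(V)$ such that the operators of $A$ are $W$-invariant, and along every polar hyperplane and every mirror $A$ is Fuchsian and satisfies the Hecke relation.
\end{theorem}

\subsection{The classification}
For a mirror $H$ of $W$ let $\alpha_H\in V^*$ be its equation. Let $e_{H,j}\in\C W_H$, $j\in\Z/l_H\Z$, be the primitive idempotent with $e_{H,j}\alpha_H^j=\alpha_H^j$. Fix numbers $k=(k_{H,j})$, constant on $W$-orbits of mirrors. The Dunkl operators
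\begin{equation}\label{dunkl}
\nabla_v=\partial_v+\sum_H\frac{\la\alpha_H,v\ra}{\alpha_H}\,a_H,\qquad a_H=\sum_jk_{H,j}e_{H,j},\qquad v\in V,
\end{equation}
commute \cite{DO}. (In \cite{DO} $k_{H,0}=0$; the general case follows by conjugation by a product of powers of the $\alpha_H$.) For $f\in\C[V^*]^W$, the operator $f(\nabla)$ acts on invariant functions as a differential operator $C_f$. The operators $C_f$ form the {\it Calogero--Moser system} of $(W,k)$. For $W=1$ they have constant coefficients. For $n=1$ they are polynomials in a Bessel operator of order $|W|$. For a Coxeter group with reflections $s_H$ and $a_H=m_Hs_H$, they include $\Delta-\sum_Hm_H(m_H+1)(\alpha_H,\alpha_H)/\alpha_H^2$.

The degree of a rational function is the degree of the numerator minus that of the denominator. For an operator $P$ with rational coefficients let $\deg P$ be the largest degree of a coefficient. We call $A$ {\it asymptotically constant} if its coefficients are rational and for every $L\in A$ there is $\chi_L\in\C[V^*]$ with $\deg(L-\chi_L(\partial))<0$. Then $L\mapsto\chi_L$ is an injective homomorphism. By Theorem~\ref{structure}, rationality is no restriction on a bispectral algebra.

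\begin{theorem}\label{classification}
For an elliptic, asymptotically constant algebra $A$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] $A$ is bispectral.
\item[\rm(b)] $A$ satisfies the ad-condition.
\item[\rm(c)] The conclusion of Theorem~\ref{structure} holds.
\item[\rm(d)] After a shift, there are a finite complex reflection group $W$, multiplicities $k$, and a $W$-invariant differential operator $S\neq0$ with rational coefficients, such that all $\chi_L$ are $W$-invariant and
\begin{equation}\label{darboux}
L\,S=S\,C_{\chi_L},\qquad L\in A.
\end{equation}
\end{itemize}
In this case the fraction field of $\Theta$ is $\C(V)^W$. One can take $u=S\sum_w\Psi_w$, where $(\Psi_w)$ solves the KZ and dynamical equations \eqref{kz}, \eqref{dyn} below, and one can take for $B$ a Darboux transform of the Calogero--Moser system of $(W,k)$ on $V^*$.
\end{theorem}

\noindent{\it Examples.} The Airy operator $\partial^2-z$ generates an elliptic bispectral algebra for which (d) fails. The function
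$$u=\exp\Bigl(z_1\mu_1+z_2\mu_2+\frac1{z_1\mu_2}\Bigr)$$
is an eigenfunction of $\partial_{z_2}$ and $\partial_{z_1}\partial_{z_2}+z_1^{-2}$, and also of $\partial_{\mu_1}$ and $\partial_{\mu_1}\partial_{\mu_2}+\mu_2^{-2}$. It has an essential singularity along $z_1=0$, so (d) fails again. Here only (E2) is violated.

\begin{corollary}\label{rankone}
For an elliptic algebra $A$ of rank one the following are equivalent:
\begin{itemize}
\item[\rm(i)] $A$ is bispectral;
\item[\rm(ii)] the coefficients of $A$ are rational;
\item[\rm(iii)] there are an operator $S\ne0$ with rational coefficients and polynomials $\chi_L$ such that $LS=S\chi_L(\partial)$ for all $L\in A$.
\end{itemize}
\end{corollary}

Let $\Delta$ be the Laplace operator of the standard bilinear form on $V$. Following \cite{CFV}, \cite{BC}, we call $U$ a {\it generalized locus potential} if, after a translation, it is invariant under a finite group $W$ generated by orthogonal reflections and
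$$U=\mathrm{const}+\sum_H\frac{m_H(m_H+1)}{x_H^2},$$
where the sum is over finitely many non-isotropic affine hyperplanes $H=\{x_H=0\}$ with $(dx_H,dx_H)=1$, subject to the following condition. If $H$ is not a mirror of $W$, then $m_H$ is a positive integer and $U(z)-U(s_Hz)$ vanishes along $H$ to order at least $2m_H$.

\begin{corollary}\label{schr}
If $\Delta-U$ belongs to an elliptic, asymptotically constant, bispectral algebra, then $U$ is a generalized locus potential.
\end{corollary}

\begin{corollary}\label{homog}
Let $A\ni\Delta-U$ be a commutative algebra generated by operators $L$ which are homogeneous of degree $-\ord L$ and whose principal symbols are constant and have no common zero in $V^*\setminus\{0\}$. Then $A$ is bispectral, it satisfies {\rm(d)}, and $U$ is a generalized locus potential.
\end{corollary}

For potentials with poles on hyperplanes and non-integer multiplicities, the need for reflection symmetry was discovered by K.~Taniguchi \cite{T}.

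\section{KZ and dynamical equations. Darboux transformations}\label{KZ}

\subsection{Commuting operators with constant symbols}\label{prelim}
Let $A$ be a commutative algebra with constant principal symbols which satisfies (E2). Taking powers and generic linear combinations, we find $L_1,\dots,L_n\in A$, of the same order $d$, whose symbols $f_1,\dots,f_n$ have no common zero in $V^*\setminus\{0\}$. We fix them for the rest of the paper. The map $f=(f_1,\dots,f_n)$ is finite, so for generic $p$ the differentials $f_i'(p)$ form a basis of $V$. The ring $\C[V^*]$ is free over $\C[f]$, with a homogeneous basis $\pi_1=1,\pi_2,\dots,\pi_r$, where $r=d^n$. Hence $A$ is a finite module over $\C[L]=\C[L_1,\dots,L_n]$.

By induction on the order, every differential operator has a unique expression
\begin{equation}\label{normal}
P=\sum_{a,m}q_{a,m}(z)\,\pi_a(\partial)L_1^{m_1}\cdots L_n^{m_n},\qquad \deg\pi_a+d|m|\le\ord P.
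\end{equation}
So the system $L_iu=\lambda_iu$ is a flat connection of rank $r$ for the vector $(\pi_a(\partial)u)$. It is regular wherever the $L_i$ are.

\begin{lemma}\label{ideal}
Let $\mathbb F$ be the field of meromorphic functions or, if the $L_i$ have rational coefficients, of rational functions. Let $D$ be the ring of differential operators over $\mathbb F$. A non-zero left ideal $I\subset D$ with $IL_i\subset I$ for all $i$ contains a non-zero element of $\C[L]$.
\end{lemma}
{\it Proof.} Let $\lambda_i$ act on $D/I$ as right multiplication by $L_i$. By \eqref{normal}, $D/I$ is a finite $\mathbb F[\lambda]$-module. The image in it of the operators of order at most $N$ has dimension $O(N^{n-1})$, so its annihilator is non-zero. The annihilator is stable under differentiation of coefficients. Take a non-zero element of it with the least number of monomials and with one coefficient equal to $1$. All its coefficients are constant. Apply it to the class of $1$. \qed

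\medskip
In particular, if $u\not\equiv0$ satisfies \eqref{first} with $n$ independent eigenvalues, then no non-zero operator in $z$ annihilates $u$.

\begin{lemma}\label{adlemma}
A bispectral elliptic algebra satisfies the ad-condition.
\end{lemma}
{\it Proof.} We have $((\ad L)^N\theta_\Lambda)u=((-\ad\lambda_L)^N\Lambda)u$, which vanishes for $N>\ord\Lambda$. Hence $\theta_\Lambda\in\Theta$. \qed

\begin{lemma}\label{inverse}
Let $L\mapsto L'$ be an isomorphism $A\to A'$ of two algebras as above, with rational coefficients. Let $S\neq0$ be an operator with rational coefficients such that $LS=SL'$ for all $L$. Then there are $Q\ne0$ with rational coefficients and $L_0\in A$ such that
$$QS=L_0',\qquad SQ=L_0,\qquad QL=L'Q\quad(L\in A).$$
If $S$ and the operators of $A'$ are $W$-invariant, then so is $Q$.
\end{lemma}
{\it Proof.} Lemma~\ref{ideal}, applied to $A'$ and $I=DS$, gives $QS=L_0'\neq0$. Now $SQS=L_0S$ and $QLS=L'QS$, and $S$ can be cancelled. \qed

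\subsection{The equations of a reflection group}
The rational Cherednik algebra $\Hb$ is generated by $\C[V]$, $W$ and the operators \eqref{dunkl}. By \cite{EG}, multiplication gives an isomorphism $\Hb=\C[V]\otimes\C W\otimes\C[\nabla]$. Besides commutativity of the two polynomial subalgebras and $W$-equivariance, the defining relations are
\begin{equation}\label{relation}
[\nabla_v,\zeta]=\la\zeta,v\ra+\sum_H\frac{\la\alpha_H,v\ra\la\zeta,v_H\ra}{\la\alpha_H,v_H\ra}\sum_j(k_{H,j+1}-k_{H,j})e_{H,j},\qquad\zeta\in V^*,
\end{equation}
where $v_H$ spans the $W_H$-stable line complementary to $H$. A $W$-invariant element $P\in\Hb$ acts on invariant functions as a differential operator $\Res P$. These operators form an algebra $\Uc$, with the following properties.
\begin{itemize}
\item[(U1)] $C_f-f(\partial)$ has order less than $\deg f$, and has negative degree.
\item[(U2)] $\ad C_f$ is locally nilpotent on $\Uc$.
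\item[(U3)] For a $W$-invariant operator $P$ with rational coefficients there is a non-zero $\delta\in\C[V]^W$ such that $\delta P$ and $P\delta$ lie in $\Uc$.
\end{itemize}
Property (U1) is clear from \eqref{dunkl}. Property (U2) holds because $[f(\nabla),\zeta]\in\C[\nabla]W$ commutes with $f(\nabla)$. Property (U3) follows by induction on the order, since the symbols of $\Uc$ span $\C[V\times V^*]^W$.

Let $\Hb^*$ be the Cherednik algebra of $(W,k)$ on $V^*$, with Dunkl operators $\nabla^*_\zeta$. By \eqref{relation}, the formulas $\nabla_v\mapsto v$, $\zeta\mapsto\nabla^*_\zeta$, $w\mapsto w^{-1}$ define an anti-isomorphism $\flat:\Hb\to\Hb^*$. Thus left and right multiplication make $\Hb$ a module over $\Hb\otimes\Hb^*$, which is free over $\C[V\times V^*]$ with basis $W$. After the equations of the mirrors in $V$ and $V^*$ are inverted, $\Hb\otimes\Hb^*$ contains all partial derivatives. So $\Hb$ becomes a flat bundle of rank $|W|$. Its local homomorphisms $w\mapsto\Psi_w(z,\mu)$ to holomorphic functions are the solutions of the compatible system
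\begin{align}
\partial_v\Psi_w&=\la w\mu,v\ra\Psi_w-\sum_H\frac{\la\alpha_H,v\ra}{\la\alpha_H,z\ra}\Psi_{a_Hw},\qquad v\in V,\label{kz}\\
\partial_\zeta\Psi_w&=\la w\zeta,z\ra\Psi_w-\sum_H\frac{\la\zeta,v_H\ra}{\la\mu,v_H\ra}\Psi_{wa_H},\qquad\zeta\in V^*.\label{dyn}
\end{align}
Here $\partial_v$ acts on $z$, $\partial_\zeta$ acts on $\mu$, and $\Psi$ is linear in its subscript. For $W=S_n$ and $a_H=-s_H/\kappa$ these are, up to a scalar factor and a rescaling of $\mu$, the KZ and dynamical equations of \cite{FMTV} in the zero weight space of the $sl_n$-module $(\C^n)^{\otimes n}$.

Choose a solution with $\psi=\sum_w\Psi_w\not\equiv0$. A $W$-invariant $P\in\Hb$ commutes with $\sum_ww$, so $(\Res P)\psi=(\Res P^\flat)\psi$. We write this as
\begin{equation}\label{flat}
P\psi=P^\flat\psi,\qquad P\in\Uc,
\end{equation}
where $P^\flat$ is a differential operator in $\mu$. We have $C_f^\flat=f(\mu)$, and the operators $\theta^\flat$, $\theta\in\C[V]^W$, form the Calogero--Moser system on $V^*$. By Lemma~\ref{ideal}, no non-zero operator in $\mu$ annihilates $\psi$.

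\begin{proposition}\label{sufficient}
Suppose that \eqref{darboux} holds. Then $A$ is bispectral with $u=S\psi$, and $B$ is a Darboux transform of the Calogero--Moser system on $V^*$. Moreover, $\Theta$ contains a non-zero ideal of $\C[V]^W$.
\end{proposition}
{\it Proof.} Take $Q$ and $L_0$ from Lemma~\ref{inverse}, and put $\chi_0=\chi_{L_0}$. We have $Lu=\chi_L(\mu)u$ and $Qu=\chi_0(\mu)\psi$. So $u\not\equiv0$, and no non-zero operator in $\mu$ annihilates $u$.

Choose $\delta$ with $\delta S,\,Q\delta\in\Uc$. For $\theta\in\delta^2\C[V]^W$ the operator $P=Q\theta S$ lies in $\Uc$. By (U2), each $\ad L$ is nilpotent on $SPQ=L_0\theta L_0$, and hence on $\theta$. Put $\Lambda_\theta=P^\flat\circ\chi_0^{-1}$. By \eqref{flat},
$$L_0\,\theta u=SP\psi=P^\flat u=L_0\,\Lambda_\theta u.$$
For fixed generic $\mu$, both $\theta u$ and $\Lambda_\theta u$ are generalized eigenfunctions of $L_0$ with the eigenvalue $\chi_0(\mu)\ne0$. Therefore $\Lambda_\theta u=\theta u$. The commutators of the $\Lambda_\theta$ annihilate $u$, so they vanish. Finally, $\delta u=(\delta S)^\flat\psi$ gives $\Lambda_\theta(\delta S)^\flat=(\delta S)^\flat\theta^\flat$. \qed

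\section{The symmetry group}\label{group}

We first note that if every $\ad L_i$ is nilpotent on an operator $P$, then {\it $P^{(0)}$ is a polynomial in $z$}. Indeed, $P^{(0)}$ is killed by powers of the derivatives in $z$ along the vectors $f_i'(p)$, and these form a basis of $V$ for generic $p$. In particular, $\Theta\subset\C[V]$. Let $K$ be the fraction field of $\Theta$.

\begin{proposition}\label{invariance}
Let $A$ be an elliptic algebra satisfying the ad-condition. After a shift, there is a finite group $G\subset GL(V)$ such that $K=\C(V)^G$, and the operators of $A$ have rational coefficients and are $G$-invariant.
\end{proposition}
{\it Proof.} Let $\Fc$ be the algebra generated by $A$ and $\Theta$. Each $\ad L$ is locally nilpotent on $\Fc$, so the elements of order zero in $\Fc$ lie in $\Theta$. Applying this to $(\ad\theta)^dL_i$, we get $f_i(d\theta)\in\Theta$ for all $\theta\in\Theta$.

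The extension $\C(V)/K$ is finite. A conjugate of $z$ over $K$ is, near a generic point, a biholomorphic map $g$ with $\theta\circ g=\theta$ for all $\theta\in\Theta$. Then
$$f_i\bigl(d\theta(gz)\bigr)=f_i\bigl(d\theta(z)\bigr)=f_i\bigl(g'(z)^*d\theta(gz)\bigr).$$
The covectors $d\theta(gz)$ fill $V^*$, so $g'(z)^*$ preserves all $f_i$. There are finitely many such linear maps. Hence $g'$ is constant and $g$ is affine. Thus $\C(V)/K$ is a Galois extension whose group $G$ consists of affine maps. We move a fixed point of $G$ to the origin.

The operators $\theta^{-1}P$, with $\theta\in\Theta$ and $P\in\Fc$, form an algebra $K\Fc$, whose elements of order zero form $K$. Choose independent $\theta_1,\dots,\theta_n\in\Theta$ as local coordinates. In these coordinates the leading coefficients of any element of $K\Fc$ lie in $K$, being multiples of its iterated commutators with the $\theta_j$. For a suitable $\theta$, the first order operators $(\ad\theta)^{d-1}L_i$ have linearly independent vector fields, which are multiples of $f_i'(d\theta)$. So $K\Fc$ contains operators $\partial/\partial\theta_j+\varphi_j$ with meromorphic $\varphi_j$. By induction on the order, they generate $K\Fc$ together with $K$. Put $\varphi=\sum\varphi_jd\theta_j$.

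Write $L_i$ as a polynomial of degree $d$ in these operators with coefficients in $K$. Omitting the $\varphi_j$ gives a $G$-invariant operator $\widetilde L_i$ with rational coefficients, and
$$\la\varphi(z),f_i'(p)\ra=L_i^{(1)}(p)-\widetilde L_i^{(1)}(z,p).$$
By (E1), it follows that $\varphi$ is rational and that $g^*\varphi-\varphi$ has constant coefficients for all $g\in G$. Averaging over $G$, we see that $\varphi$ is the sum of a $G$-invariant form and a constant form $\mu_0$. We may subtract elements of $K$ from the $\varphi_j$, and so assume $\varphi=\mu_0$. Then $e^{\la\mu_0,z\ra}K\Fc e^{-\la\mu_0,z\ra}$ is generated by $K$ and the $\partial/\partial\theta_j$. \qed

\medskip
We let $W$ be the subgroup of $G$ generated by reflections. The stabilizer in $G$ of a generic point of a hyperplane $H$ is $W_H$.

\section{Singularities}\label{sing}

\subsection{The polar divisor}

\begin{proposition}\label{planes}
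The poles of an elliptic algebra $A$ with rational coefficients lie on finitely many hyperplanes. If $A$ contains an operator $\Delta-U$, then these hyperplanes are not isotropic.
\end{proposition}
{\it Proof.} The algebra is finitely generated, so there are finitely many irreducible polar hypersurfaces. Let $Y$ be one of them, with equation $x=0$. Let $j$ be the least number such that $L_0^{(j)}$ has a pole along $Y$ for some $L_0\in A$. By (E1), $j\ge2$. Consider the operators $L_0,L_1,\dots,L_n$, together with $L_{n+1}=\Delta-U$ in the second case, and denote their principal symbols by $f_i$. Let $s$ be the highest order of a pole among the $L_i^{(j)}$. At a generic point of $Y$, let $c_i(p)$ be the coefficient of $x^{-s}$ in $L_i^{(j)}$, and let $\nu=dx\in V^*$.

Since $[L_i,L_{i'}]=0$, the expression $\{f_i,L_{i'}^{(j)}\}-\{f_{i'},L_i^{(j)}\}$ has no pole along $Y$. Hence $c_{i'}\partial_\nu f_i=c_i\partial_\nu f_{i'}$. So $c_i=\phi\,\partial_\nu f_i$ for all $i$, where $\phi(p)$ is a non-zero homogeneous rational function of degree $1-j<0$. An irreducible factor $q$ of its denominator divides all $\partial_\nu f_i$, and therefore divides the Jacobian of $f=(f_1,\dots,f_n)$. There are finitely many such $q$. At a generic point of $\{q=0\}$ the differential of the finite map $f$ has rank at least $n-1$, and it kills $\nu$. So $q$ determines the direction of $\nu$. Thus the conormal direction of $Y$ is constant, and $Y$ is a hyperplane.

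In the second case $q$ divides $\partial_\nu(p,p)=2(\nu,p)$. If $(\nu,\nu)=0$, then $d\cdot f_i(\nu)=(\partial_\nu f_i)(\nu)=0$ for $i=1,\dots,n$, which is impossible. \qed

\subsection{The order of the poles}\label{local}
Let $A$ be as in Proposition~\ref{invariance}. Fix a polar hyperplane or mirror $H$ and put $l=l_H$. Use coordinates $(x,y)$ centered at a generic point $z_0\in H$, as in Sect.~\ref{results}, and let $p=(\xi,\eta)$ be the dual coordinates. For $\theta\in\Theta$ let $\theta^0$ be its homogeneous part of lowest degree in $(x,y)$. These parts span an algebra $\Theta^0$.

\begin{lemma}\label{theta0}
We have $x^a\in\Theta^0$ for some $a>0$. The functions $x^l$ and $y_j$ are quotients of homogeneous elements of $\Theta^0$.
\end{lemma}
{\it Proof.} Since $\Theta$ has transcendence degree $n$, some non-zero $\theta\in\Theta$ vanishes on $H$. At a generic point, $\theta^0$ is a multiple of $x^a$. Next, take a polynomial which agrees to high order with $x^l$, or with $y_j$, at $z_0$, and which vanishes to high order at the other points of $Gz_0$. Its average over $G$ has the required lowest part, up to a factor, and is a quotient of two elements of $\Theta$. \qed

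\begin{proposition}\label{fuchs}
$A$ is Fuchsian along $H$.
\end{proposition}
{\it Proof.} Let $L\in A$ have order $m$, and suppose first that $L^{(0)}(dx)\ne0$. Let $\omega$ be the least number such that $L^{(j)}$ has a pole of order at most $\omega j$ for all $j$. Suppose that $\omega>1$.

Give $x,y_j$ the weight $-1$ and give the derivatives the weight $\omega$. A commutator lowers the weight by at least $\omega-1>0$, and its leading part is given by the Poisson bracket. As $z_0$ is generic, the part of $L$ of highest weight is a polynomial
$$F(x,\xi,\eta)=L^{(0)}(\xi,\eta)+\sum_{j\ge2}x^{-\omega j}F_j(\xi,\eta),\qquad\deg F_j=m-j,$$
in $x^{-1},\xi,\eta$, and not all $F_j$ vanish. The derivation $X=\{F,\cdot\,\}$ is nilpotent on every element of $\Theta^0$. The elements of $\C[x^{\pm1},y,\xi,\eta]$ on which $X$ is nilpotent form a Poisson algebra $R$, containing $F$ and $\Theta^0$. We shall show that all $F_j$ vanish after all.

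We need two facts about $R$. On $\C[x^{\pm1},\xi,\eta]$ the derivation $X$ lowers the degree in $x$. It lowers a negative degree by exactly one, so it is not nilpotent on a non-zero element of negative degree. Therefore
\begin{equation}\label{nilp}
X^{a+1}x^a=0.
\end{equation}
Next, the coefficient of $\xi^{m-1}$ in $F$ does not depend on $x$. So $\partial_\xi^{m-1}F$ is a multiple of $\xi-\ell(\eta)$, for a linear function $\ell$. Taking Poisson brackets of $F$ with $x^a$, we see that $R$ contains $x^{(a-1)(m-1)}(\xi-\ell)$ and $x^{(a-1)m}$. Hence $h=x(\xi-\ell)$ is a quotient of two elements of $R$, the denominator being a power of $x$.

Let $\Bbbk$ be the algebraic closure of $\C(\lambda,\eta)$. Let $\xi_1,\dots,\xi_m$ be the roots of the equation $F=\lambda$ in the field of Puiseux series in $x$ over $\Bbbk$, whose valuation we denote by $\val$. Put $h_i=x(\xi_i-\ell)$, so that $\sum h_i=0$. Under the substitution $\xi=\xi_i$, the derivation $X$ becomes $F_\xi\,d/dx$. By \eqref{nilp} there is a Puiseux series $\tau_i$ with $X\tau_i=1$, namely the quotient of the last two non-zero terms of the sequence $X^sx^a$. We normalize it to have no constant term. Then $x^a$ is a polynomial in $\tau_i$ of degree at most $a$, and $h_i\in\Bbbk(\tau_i)$. Put $\rho_i=\val\tau_i$. Since $\partial_\lambda\xi_i=1/F_\xi=d\tau_i/dx$, we obtain
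\begin{equation}\label{rho}
\rho_i\ge1,\qquad\val h_i\in\rho_i\Z,\qquad\val\partial_\lambda\xi_i=\rho_i-1.
\end{equation}

{\it The $h_i$ have no poles.} Suppose that $\min\val h_i=-\epsilon<0$. Since $\sum h_i=0$, there are $i,i'$ such that $h_i$, $h_{i'}$ and $h_i-h_{i'}$ all have valuation $-\epsilon$. By \eqref{rho}, $\rho_i,\rho_{i'}\le\epsilon$. Write $F=\mathrm{const}\cdot\prod_s(\xi-\sigma_s)$, where the Puiseux series $\sigma_s$ do not depend on $\lambda$. Differentiation in $\lambda$ does not decrease valuations, so both $\val(\xi_i-\sigma_s)$ and $\val(\xi_{i'}-\sigma_s)$ are at most $\epsilon-1$. One of them is at most $\val(\xi_i-\xi_{i'})=-\epsilon-1$. Summing over $s$ gives $0=2\val\lambda\le-2m$, a contradiction.

{\it The $h_i$ vanish at $x=0$.} Let $c=h_i(0)\in\Bbbk$, the residue of $\xi_i$. By \eqref{rho}, $\partial_\lambda c=0$. Since $Xy_j=F_{\eta_j}=-F_\xi\,\partial_{\eta_j}\xi_i$, the substitution extends, compatibly with $X$, by
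$$y_j=y_j^*-\int\partial_{\eta_j}\xi_i\,dx,$$
where the $y_j^*$ are new indeterminates. This substitution is injective on $\C[x,y]$. It takes elements of $R$ to polynomials in $\tau_i$ with coefficients in $\Bbbk(y^*)$. By Lemma~\ref{theta0}, the image of $y_j$ cannot contain $\log x$. Hence $\partial_{\eta_j}c=0$. The homogeneity of $F$ gives
$$x\,\partial_x\xi_i+\omega\,\xi_i=\omega\sum_j\eta_j\partial_{\eta_j}\xi_i+\omega m\lambda\,\partial_\lambda\xi_i.$$
Comparing residues, we get $(\omega-1)c=0$.

Now \eqref{rho} gives $\val h_i\ge\rho_i\ge1$. So no root $\xi_i$ has a pole, and all $F_j$ vanish. This contradiction shows that $\omega\le1$.

If $L^{(0)}(dx)=0$, choose $i$ with $f_i(dx)\ne0$ and apply the above to $L_i^m$ and $L^d+L_i^m$. For $\omega=1$ it follows that $L^d$ has weight at most $md$. Weights add under multiplication, so $L$ has weight at most $m$, as required. \qed

\section{Derivation of the Hecke relation}\label{hecke}

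Let $\Oc$ be the ring of holomorphic functions in a small polydisc centered at $z_0$. We consider functions on the universal cover of the complement of $H$ in this polydisc. Let $E$ be the space of those annihilated by an ideal of finite codimension in $\C[L]$. It is spanned by the generalized common eigenfunctions of $L_1,\dots,L_n$, for all eigenvalues. The first lemma does not use the ad-condition.

\begin{lemma}\label{nilsson}
Let an elliptic algebra be Fuchsian along $H$.

{\rm(i)} Every $u\in E$ is a finite sum of terms $x^\beta(\log x)^jc(x,y)$, where $c\in\Oc$ and $\beta$ lies in a finite set independent of $u$.

{\rm(ii)} Let $u_1,\dots,u_r$ be a basis of solutions of $L_iu=\lambda_iu$. The inverse of the matrix $(\pi_a(\partial)u_s)$ is $O(|x|^{-N})$ as $x\to0$ along a ray, with $N$ independent of $\lambda$.
\end{lemma}
{\it Proof.} Consider the algebra generated by $\Oc$, $x\partial_x$ and the $x\partial_{y_j}$. It contains the operators $x^{\deg\pi_a+d|m|}\pi_a(\partial)L_1^{m_1}\cdots L_n^{m_n}$, and comparison of symbols shows that they form its basis over $\Oc$. So for a solution of $L_iu=\lambda_iu$ the vector $Y=(x^{\deg\pi_a}\pi_a(\partial)u)$ satisfies
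$$x\,\partial_xY=\Omega(x,y,x^d\lambda)\,Y,$$
with $\Omega$ holomorphic in $(x,y)$ and polynomial in the last argument. For general $u\in E$ the same holds with commuting matrices in place of the $\lambda_i$. The residue $\Omega(0,y,0)$ does not depend on $\lambda$. Gronwall's inequality gives (ii), and shows that elements of $E$ have moderate growth. They lie in finite dimensional spaces stable under monodromy, so they have expansions as in (i). In each class modulo $\Z$, the lowest exponent occurring in $Y$ is an eigenvalue of $\Omega(0,y,0)$ for generic $y$, hence for $y=0$. \qed

\begin{proposition}\label{heckeprop}
In the situation of Sect.~\ref{local}, the operator $T=T_H$ on $E$ is annihilated by a polynomial of degree $l$.
\end{proposition}
{\it Proof.} We pass to lowest terms at $z_0$ and compare ranks of modules over $\C[f]$.

Give $x^\beta(\log x)^jy^\alpha$ the degree $\mathrm{Re}\,\beta+|\alpha|$, and give the derivatives the degree $-1$. Denote by $u^0$ and $P^0$ the parts of lowest degree of a function $u\in E$ and of an operator $P$ with coefficients in $\Oc[x^{-1}]$. For a subspace $E'\subset E$ let $E'^0$ be the span of the $u^0$, $u\in E'$. By Lemma~\ref{nilsson}, the degrees occurring in $E^0$ form a discrete set bounded from below.

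By Proposition~\ref{fuchs}, $L_i^0$ has degree $-d$ and principal symbol $f_i$. These operators commute. Let $\Fc^0$ be the algebra generated by them and by $\Theta^0$. Each $\ad L_i^0$ is locally nilpotent on $\Fc^0$. So the principal symbols of elements of $\Fc^0$ are polynomials in $(x,y)$, by the remark at the beginning of Sect.~\ref{group}. In particular, a non-zero homogeneous element of degree $-s$ has order at least $s$. The elements of degree $-s$ and order $s$, for all $s\ge0$, therefore span an algebra $A^0$, which the symbol map embeds in $\C[V^*]$. It contains $\C[f]$. Let $K^0$ be its fraction field.

{\it Step 1. We have $[K^0:\C(f)]\ge r/l$.} For $t\in\C^n$ put $f_t=\sum t_if_i$. If $\theta^0\in\Theta^0$ has degree $s$, then $(\ad\sum t_iL_i^0)^s\theta^0$ lies in $A^0$ and has the symbol $s!\,\theta^0(f_t'(p))$. By Lemma~\ref{theta0}, $K^0$ contains $\partial_{\eta_j}f_t$ and $(\partial_\xi f_t)^l$ for generic $t$, hence their coefficients in $t$. Number the $f_i$ so that $\partial_\xi f_1\ne0$. The field $K'=K^0(\partial_\xi f_1)$ has degree at most $l$ over $K^0$ and contains all first derivatives of all $f_i$. Being algebraic over $\C(f)$, it is stable under all partial derivatives. So it contains the derivatives of the $f_i$ of order $d-1$. These span the linear forms, since the $f_i$ have no common non-zero root. Thus $K'=\C(V^*)$, which has degree $r$ over $\C(f)$.

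{\it Step 2. The graded dual of $E^0$ is a $\C[f]$-module with at most $r$ generators.} Here $f_i$ acts as the transpose of $L_i^0$. The common kernel of the $L_i^0$ on $E^0$ has dimension at most $r$, by \eqref{normal} applied to these operators. By induction on the degree, the graded components of $E^0$ are finite dimensional. The claim follows from the graded Nakayama lemma.

{\it Step 3.} By the definition of $\Theta$, multiplication by $\theta\in\Theta$ preserves $E$. The operator $T$ commutes with $\Theta$ and the $L_i$, does not decrease the lowest degree of a function, and is locally finite on $E$. Suppose that no polynomial of degree $l$ annihilates it. Then its minimal polynomial on some finite dimensional subspace has degree greater than $l$. So there are polynomials $b_0=1,b_1,\dots,b_{l+1}$, each dividing the next, such that the spaces $E_j=\ker b_j(T)$ strictly increase. Each $E_j^0$ is a graded $\Fc^0$-submodule of $E^0$.

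Let $E^{\ge N}\subset E$ be the subspace of functions with no terms of degree less than $N$. The part of $E_j^0/E_{j-1}^0$ in degrees less than $N$ has the same dimension as
$$E_j/\bigl(E_{j-1}+E_j\cap E^{\ge N}\bigr).$$
The operator $b_{j-1}(T)$ maps this space to $E/E^{\ge N}$. Take $u\in E_j\setminus E_{j-1}$ and put $u'=b_{j-1}(T)u\ne0$. The image contains the classes of all $\theta u'$, $\theta\in\Theta$, and $(\theta u')^0=\theta^0u'^0$. By Lemma~\ref{theta0}, $\Theta^0$ contains $n$ algebraically independent homogeneous elements. So the dimension in question is at least $cN^n$ for large $N$, with $c>0$.

The graded dual of $E_j^0/E_{j-1}^0$ is a finite $\C[f]$-module by Step 2, and this estimate shows that it has positive rank. It is also an $A^0$-module, so after tensoring with $\C(f)$ it becomes a non-zero vector space over $K^0$. By Step 1 its rank is at least $r/l$. Adding over $j=1,\dots,l+1$ and using Step 2, we get $(l+1)r/l\le r$, a contradiction. \qed

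\section{Main theorems}\label{main}

\noindent{\bf Proof of Theorem~\ref{structure}.} Combine Lemma~\ref{adlemma} with Propositions~\ref{invariance}, \ref{planes}, \ref{fuchs} and \ref{heckeprop}. \qed

\subsection{The intertwining operator}

\begin{proposition}\label{intertwiner}
In Theorem~\ref{classification}, condition {\rm(c)} implies {\rm(d)}, with the same group $W$. The principal symbol of $S$ has neither a zero nor a pole along a polar hyperplane which is not a mirror.
\end{proposition}
{\it Proof.} Below $H$ runs over the mirrors and the polar hyperplanes, and $x_H$ is an equation of $H$. We may write
$$b_H(T)=\prod_{j=0}^{l_H-1}\bigl(T-e^{2\pi i\beta_{H,j}/l_H}\bigr),$$
where the $\beta_{H,j}$ are constant on $W$-orbits, and equal roots have equal $\beta_{H,j}$. For a mirror put
\begin{equation}\label{mult}
k_{H,j}=-\beta_{H,j}-j,\qquad 0\le j<l_H.
\end{equation}
For an orbit $o$ of hyperplanes, the polynomial $\delta_o=\prod_{H\in o}x_H^{l_H}$ is $W$-invariant. Put $\beta_o=0$ if $o$ consists of mirrors, and $\beta_o=\beta_{H,0}$, $H\in o$, otherwise. For a large integer $N$ let
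$$\gamma=\prod_o\delta_o^{\,N-\beta_o},\qquad M=\Uc\,\gamma\,A.$$
Every element of $M$ is $\gamma$ times a $W$-invariant operator with rational coefficients, whose poles lie on the hyperplanes $H$.

{\it Step 1. There is $N_1$ such that $Qu=O(|x|^{-N_1})$ near a generic point of $H$, for all $Q\in M$ and all common eigenfunctions $u$ of $A$.}

If $H$ is not a mirror, then $\gamma u$ is holomorphic, by Lemma~\ref{nilsson} and the Hecke relation. The coefficients of $\Uc$ are holomorphic as well, and the claim follows.

Let $H$ be a mirror. Put $l=l_H$, $\beta_j=\beta_{H,j}$ and $\vartheta=x\partial_x$. For $s\ge0$ let $\Lc_s$ be the space of multivalued functions of $x$ killed by the product of the operators $\vartheta-\beta_j$ with $0\le j\le\min(s,l-1)$. Put $\Lc=\Lc_{l-1}$ and $\Lc_{-1}=0$. Consider
$$\mathcal M=\sum_{s\ge0}x^s\Oc\otimes\Lc_s\subset\Oc[x^{-1}]\otimes\Lc.$$
Here $W_H$ acts on the first factor only, and $\partial_x$ acts as $\partial_x\otimes1+x^{-1}\otimes\vartheta$. By \eqref{mult},
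$$(\partial_x+x^{-1}a_H)(x^s\otimes\phi)=x^{s-1}\otimes(\vartheta-\beta_s)\phi,\qquad0\le s<l,$$
and $(\vartheta-\beta_s)\Lc_s\subset\Lc_{s-1}$. So $\mathcal M$ is stable under $\partial_x+x^{-1}a_H$, and also under $\partial_{y_j}$, $\Oc$ and $W_H$. The remaining terms of \eqref{dunkl} have holomorphic coefficients in our polydisc. Hence the induced module $\mathrm{Ind}_{W_H}^W\mathcal M$, which lives on the $W$-translates of the polydisc, is stable under $\Hb$. Its space of invariants $\mathcal M^{W_H}$ is therefore stable under $\Uc$. By Lemma~\ref{nilsson} and the Hecke relation, $\gamma u$ lies in $x^l\Oc^{W_H}\Lc$, and so in the image of $\mathcal M^{W_H}$ under multiplication. Thus $Qu\in\Oc\Lc$, which proves the claim.

{\it Step 2. The degrees $\deg(\gamma^{-1}Q)$, for $0\ne Q\in M$, are bounded from below.}

For generic $\lambda$ the algebra $A/\sum A(L_i-\lambda_i)$ is semisimple. So the system $L_iu=\lambda_iu$ has a basis of solutions $u_s$ consisting of common eigenfunctions of $A$. Write $Q$ in the form \eqref{normal}. Then
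$$Qu_s=\sum_a\Bigl(\sum_mq_{a,m}\lambda^m\Bigr)\pi_a(\partial)u_s.$$
By Step 1 and Lemma~\ref{nilsson}(ii), the inner sums are $O(|x|^{-N_2})$, with $N_2$ independent of $Q$ and $\lambda$. Varying $\lambda$, we get the same bound for each $q_{a,m}$, hence for the principal symbol of $Q$. So the principal symbols of all operators $\gamma^{-1}Q$ have a common denominator, and the claim follows.

{\it Step 3.} The polynomials $\chi_L$ are $W$-invariant, since the $L$ are. For $Q\in M$ the operator $C_{\chi_L}Q-QL$ lies in $M$. Both $C_{\chi_L}$ and $L$ differ from $\chi_L(\partial)$ by operators of negative degree, and commutation with $\chi_L(\partial)$ lowers the degree. So the new operator has smaller degree than $Q$. Taking a non-zero $Q$ of least degree, we get
$$C_{\chi_L}Q=QL,\qquad L\in A.$$
The subleading terms of this identity give $\{f_i,Q^{(0)}\}=\bigl(L_i^{(1)}-C_{\chi_{L_i}}^{(1)}\bigr)Q^{(0)}$. If $H$ is not a mirror, the factor on the right has no pole along $H$. Hence the order of $Q^{(0)}$ along $H$ is zero, and so $\beta_{H,0}\in\Z$. Thus $\gamma$ and $Q$ are rational and $W$-invariant. Lemma~\ref{inverse}, with the roles of the two algebras exchanged, gives $S$. The last assertion follows because $SQ\in A$ has a constant symbol. \qed

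\medskip
\noindent{\bf Proof of Theorem~\ref{classification}.} The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(a) are Lemma~\ref{adlemma}, Theorem~\ref{structure}, Proposition~\ref{intertwiner} and Proposition~\ref{sufficient}. The last of these describes $u$ and $B$, and shows that $K\supset\C(V)^W$. For the subgroup $W\subset G$ chosen in Sect.~\ref{group} this gives $G=W$, since $K=\C(V)^G$. \qed

\subsection{Algebras of rank one}
\noindent{\bf Proof of Corollary~\ref{rankone}.} Theorem~\ref{structure} gives (i)$\Rightarrow$(ii), and Proposition~\ref{sufficient} gives (iii)$\Rightarrow$(i). Assume (ii). By Propositions~\ref{planes} and \ref{intertwiner}, it is enough to show that $A$ is asymptotically constant and satisfies (c) with $W=1$.

We use the following remark. Let $R$ be $A$ or $\gr A$, and let $\phi_1,\phi_2:R\to\C[V^*]$ be homomorphisms which send each element to a polynomial whose leading part is its principal symbol. If $\phi_1(P)$ and $\phi_2(P)$ agree in their two highest degrees for all $P$, then $\phi_1=\phi_2$. Indeed, both maps are finite and, the rank being one, birational. So both are normalizations, and $\phi_2=\sigma\phi_1$ for an automorphism $\sigma$ of $\C[V^*]$. Writing a coordinate $p_i$ as $\phi_1(P)/\phi_1(P')$, we see that the polynomial $\sigma(p_i)-p_i$ has negative degree, so it is zero.

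Choose finitely many operators in $A$ whose symbols generate $\gr A$. For a polar hyperplane, let $\omega$ be the least number such that $L^{(j)}$ has a pole of order at most $\omega j$ for these operators, hence for all $L\in A$. If $\omega>1$, the parts of highest weight, defined as in Proposition~\ref{fuchs}, give a homomorphism $\gr A\to\C[V^*]$ for each $x\neq0$. By (E1) and the remark it does not depend on $x$, contrary to the choice of $\omega$. So $A$ is Fuchsian.

Similarly, let $\omega\ge0$ be the least number such that $L^{(j)}$ has degree at most $\omega j$ in $z$ for all $L$ and $j$. Keep in each $L^{(j)}$ its homogeneous part of degree $\omega j$ at infinity. For generic $z$ this gives a homomorphism to $\C[V^*]$, defined on $\gr A$ if $\omega>0$ and on $A$ if $\omega=0$. By the remark it does not depend on $z$. Hence $\omega=0$, and $A$ is asymptotically constant.

Finally, the ring of operators with rational coefficients and its submodule $\C(V)A$ both have rank $r$ over $\C(V)[\lambda]$. So a common eigenfunction of $A$ with generic eigenvalue satisfies equations $\partial_iu=c_i(z)u$, and the generic eigenspaces are lines. The monodromy acts on them by scalars, which lie in a finite set by Lemma~\ref{nilsson}. Since $\mathrm{Spec}\,A$ is irreducible, these scalars coincide. By continuity in $\lambda$, the monodromy of every system $L_iu=\lambda_iu$ is this scalar. \qed

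\subsection{Schr\"odinger operators}
\noindent{\bf Proof of Corollary~\ref{schr}.} The group $W$ preserves the symbol $(p,p)$, so its reflections are orthogonal. The covector $\mu_0$ of the shift appears in the first order term of the conjugated operator. So it is $W$-invariant, and the conjugation can be omitted. Thus $U$ is $W$-invariant after a translation.

A polar hyperplane $H$ is not isotropic, by Proposition~\ref{planes}. In orthonormal coordinates $U=\sum_{j\ge-2}c_j(y)x^j$. The lowest exponent $\beta$ of an eigenfunction satisfies $\beta(\beta-1)=c_{-2}(y)$, so $c_{-2}=m(m+1)$ is constant. If $H$ is a mirror, then $U$ is even in $x$. Otherwise the eigenfunction $S\psi$ is meromorphic along $H$, and we can take $m\in\Z_{\ge0}$.

In the latter case, consider a solution $x^{-m}\sum_{j\ge0}u_j(y)x^j$ of $(\Delta-U)u=\lambda u$. The recursion determines $u_1,\dots,u_{2m}$ from $u_0$, and then gives a condition $\mathcal Pu_0=0$, where $\mathcal P$ is a differential operator in $y$, polynomial in $\lambda$. Every holomorphic solution $\phi$ of the second order equation $C_{\chi_{\Delta-U}}\phi=\lambda\phi$ gives such a solution $u=S\phi$. Here $u_0=B_0\phi_0+B_1\phi_1$, where $\phi_0,\phi_1$ are the Cauchy data of $\phi$ on $H$, which are arbitrary, and $B_0,B_1$ are differential operators, polynomial in $\lambda$. Thus $\mathcal PB_0=\mathcal PB_1=0$.

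If $B_0=B_1=0$, then $S\phi\in x\Oc$ for all such $\phi$ and all $\lambda$. Since $\partial_x^{2s+i}\phi|_H$ has the leading term $\lambda^s\phi_i$ for $i=0,1$, the same then holds for all $\phi\in\Oc$. So all coefficients of $S$ vanish on $H$, contrary to Proposition~\ref{intertwiner}. Hence $\mathcal P=0$.

Give $\lambda$, $\partial_{y_i}$ and $c_j$ the weights $2$, $1$ and $j+2$. Then $\mathcal P$ has weight $2m+1$, and each of its terms contains some $c_j$ with odd $j$. If $c_{2j-1}$ is the first non-zero odd coefficient and $j\le m$, then the coefficient of $\lambda^{m-j}$ in $\mathcal P$ is a constant multiple of $c_{2j-1}$. The constant is the same as in one variable, where it is non-zero (\cite{DG}; see also \cite{CFV}). Therefore $c_{-1}=c_1=\dots=c_{2m-1}=0$, which is the required condition on $U(z)-U(s_Hz)$.

In both cases $c_{-1}=0$. So $U-\sum_Hm_H(m_H+1)/x_H^2$ is a polynomial, and it is constant because $A$ is asymptotically constant. \qed

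\medskip
\noindent{\bf Proof of Corollary~\ref{homog}.} We use the classical fact that a symbol which Poisson commutes with $(p,p)$, that is, a Killing tensor of flat space, is a polynomial in $z$. Such a symbol vanishes if it is homogeneous of negative degree in $z$. It follows that a non-zero homogeneous $L\in A$ of degree $-m$ has order exactly $m$, with a constant principal symbol. The relation $[\Delta-U,L]=0$ gives $\{(p,p),L^{(1)}\}=0$, so $L^{(1)}=0$. Thus $A$ is elliptic.

Let $\theta=(z,z)$. Then $[\Delta-U,\theta]=4\sum z_i\partial_i+2n$. So for homogeneous $L,L',L''\in A$ the operator $P=[L,[L',[L'',\theta]]]$ commutes with $\Delta-U$. Let $m$ be the sum of the orders of $L,L',L''$. Then $P$ has degree $2-m$ and order at most $m-3$. Its principal symbol would have negative degree in $z$, so $P=0$. Hence $\theta\in\Theta$.

The functions $(\ad\theta)^dL_i$ are non-zero multiples of $f_i(z)$, where $V$ is identified with $V^*$. They are independent and lie in $\Theta$, so $A$ satisfies the ad-condition. By Theorem~\ref{structure} its coefficients are rational, and by homogeneity it is asymptotically constant. Theorem~\ref{classification} and Corollary~\ref{schr} now apply. \qed

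\begin{thebibliography}{FMTV}

\bibitem[BHY]{BHY} B.~Bakalov, E.~Horozov, M.~Yakimov, {\it Bispectral algebras of commuting ordinary differential operators}, Comm. Math. Phys. {\bf190} (1997), 331--373.

\bibitem[BC]{BC} Yu.~Berest, O.~Chalykh, {\it Deformed Calogero--Moser operators and ideals of rational Cherednik algebras}, Comm. Math. Phys. {\bf400} (2023), 133--178.

\bibitem[BK]{BK} Yu.~Berest, A.~Kasman, {\it $\mathcal D$-modules and Darboux transformations}, Lett. Math. Phys. {\bf43} (1998), 279--294.

\bibitem[BV]{BV} Yu.~Berest, A.~Veselov, {\it On the structure of singularities of integrable Schr\"odinger operators}, Lett. Math. Phys. {\bf52} (2000), 103--111.

\bibitem[CFV]{CFV} O.~Chalykh, M.~Feigin, A.~Veselov, {\it Multidimensional Baker--Akhiezer functions and Huygens' principle}, Comm. Math. Phys. {\bf206} (1999), 533--566.

\bibitem[CV]{CV} O.~Chalykh, A.~Veselov, {\it Commutative rings of partial differential operators and Lie algebras}, Comm. Math. Phys. {\bf126} (1990), 597--611.

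\bibitem[DG]{DG} J.~J.~Duistermaat, F.~A.~Gr\"unbaum, {\it Differential equations in the spectral parameter}, Comm. Math. Phys. {\bf103} (1986), 177--240.

\bibitem[DO]{DO} C.~Dunkl, E.~Opdam, {\it Dunkl operators for complex reflection groups}, Proc. London Math. Soc. {\bf86} (2003), 70--108.

\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, {\it Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. {\bf147} (2002), 243--348.

\bibitem[FMTV]{FMTV} G.~Felder, Y.~Markov, V.~Tarasov, A.~Varchenko, {\it Differential equations compatible with KZ equations}, Math. Phys. Anal. Geom. {\bf3} (2000), 139--177.

\bibitem[HM]{HM} E.~Horozov, T.~Milanov, {\it Fuchsian bispectral operators}, Bull. Sci. Math. {\bf126} (2002), 161--192.

\bibitem[KR]{KR} A.~Kasman, M.~Rothstein, {\it Bispectral Darboux transformations: the generalized Airy case}, Physica D {\bf102} (1997), 159--176.

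\bibitem[T]{T} K.~Taniguchi, {\it On the symmetry of commuting differential operators with singularities along hyperplanes}, Int. Math. Res. Not. (2004), no.~36, 1845--1867.

\bibitem[W]{W} G.~Wilson, {\it Bispectral commutative ordinary differential operators}, J. Reine Angew. Math. {\bf442} (1993), 177--204.

\end{thebibliography}

\end{document}
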